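\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\head}[1]{\medskip\noindent{\bf #1 }\nopagebreak}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\zb}{\bar z}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}

\title{No Teichm\"uller ball is convex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in a Teichm\"uller space of complex dimension at least two, no ball for the Teichm\"uller metric is convex, whatever its center and however small its radius.

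The proof bounds the second variation of Teichm\"uller distance by a Hodge norm plus an indefinite quadratic form. At a differential with multiple zeros the Hodge norm vanishes in some directions, and we study the indefinite form in and near those directions using residues.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

\head{Convexity of balls.} Let $\cT_{g,n}$ be the Teichm\"uller space of genus $g$ surfaces with $n$ marked points, and let $d$ be the Teichm\"uller metric. Any two points are joined by a unique geodesic segment, and a set is convex if it contains the segment between any two of its points.

When $3g-3+n=1$ the space is a hyperbolic plane, and every ball is convex. In all higher dimensions, Fortier Bourque and Rafi showed that some balls are not convex \cite{FBR}. We determine which ones are.

\begin{thm}\label{T:main}
Suppose $3g-3+n\ge 2$. For every $Y\in\cT_{g,n}$ and every $r>0$, there are a unit speed geodesic $\gamma$ and an $\e>0$ such that $d(Y,\gamma(0))=r$ and
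$$d(Y,\gamma(t))\le r-\e t^2$$
for all sufficiently small $|t|$.
\end{thm}

\begin{cor}\label{C:main}
If $3g-3+n\ge2$, then no open or closed ball of positive radius in $\cT_{g,n}$ is convex.
\end{cor}

\head{The second variation of distance.} Let $Q(X)$ be the space of integrable holomorphic quadratic differentials on $X$, with simple poles allowed at the marked points. Fix $q\in Q(X)$ of area one. In flat coordinates, where $q=dz^2$, a Beltrami differential $\mu$ is a function on $X$. Integrals and $L^2$ norms of functions are taken with respect to $|q|$, so
$$N(\mu)=\int_X\mu$$
is the pairing of $\mu$ with $q$. Set
$$Q_0=\{\phi\in Q(X): \phi/q\in L^2\},$$
and let $\Pi$ be the orthogonal projection of $L^2$ onto $\{\overline{\phi/q}:\phi\in Q_0\}$. Write $\mu=\eta^{0,1}/\sqrt q$ on the holonomy double cover. Then $\norm{\Pi\mu}$ is, up to a constant factor, the Hodge norm of the harmonic part of $\eta^{0,1}$. We call $\mu$ \emph{null} if $\Pi\mu=0$.

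The flat structure also has a Beurling transform $S$, which takes $f_{\zb}$ to $f_z$; see Section \ref{S:variation} for the definition. We put
$$c(\mu)=\int_X\mu\, S\mu,$$
and we write $X_\nu$ for the deformation of $X$ with Beltrami differential $\nu$.

\begin{thm}\label{T:variation}
Suppose $q$ is the terminal differential of the Teichm\"uller map from $Y$ to $X\ne Y$. There is a constant $C$ such that, for every bounded Beltrami differential $\mu$ on $X$ and for real $t$,
$$\limsup_{t\to0}\frac{d(Y,X_{t\mu})-d(Y,X)-t\Re N(\mu)}{t^2}\le \Re c(\mu)+C\norm{\Pi\mu}^2.$$
\end{thm}

The last term vanishes when $\mu$ is null, while $c(i\mu)=-c(\mu)$. So a null geodesic direction with $c\neq0$ is enough to prove Theorem \ref{T:main}. In Section \ref{S:low} we find one when $g\le2$. For $g\geq 3$ we instead find, in Section \ref{S:high}, a null direction whose quadratic differential has a zero of high order, and we split that zero.

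\head{The source of the method.} Kahn and Wright \cite{KW} represent a tangent vector to a stratum by a Beltrami differential $\eta^{0,1}/\omega$. They modify it by $\bar\partial$ of cut-off vector fields, and show that its pairing with a quadratic differential is an area integral plus residues at the zeros of $\omega$. This leads them to a comparison of the Hodge and Teichm\"uller norms on the principal stratum.

We carry this procedure to second order, and use it off the principal stratum. There, relative deformations give non-zero tangent vectors to Teichm\"uller space that the Hodge norm does not see. Formulas \eqref{E:torus} and \eqref{E:plane} are second order analogues of their residue formula.

\head{Earlier results.} Convexity of balls would have followed from the claim of Kravetz \cite{Kra} that Teichm\"uller space is non-positively curved, which Masur disproved \cite{Mas}. Lenzhen and Rafi proved that balls are uniformly quasi-convex \cite{LR}. The non-convex balls of \cite{FBR} are obtained by approximating non-convex horoballs by large balls, with computer assistance in dimensions two and three.

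It is remarked in the introduction of \cite{FBR} that all sufficiently small balls about a given point are convex, by Whitehead's theorem for Finsler manifolds \cite{Wh}. That theorem requires smoothness and non-degeneracy conditions which the Teichm\"uller norm does not satisfy. Corollary \ref{C:main} shows that its conclusion fails at every point. The main theorem of \cite{FBR} is unaffected.

The special behavior of the norm at multiple zeros goes back to Royden \cite{Roy}. Rees proved that the distance is $C^2$ off the diagonal but not $C^{2+\e}$ \cite{R1,R2}, and Liu and Su studied the second variation of extremal length \cite{LS}. We do not use these results. The strict inequalities in Lemma \ref{L:torus} were suggested by Forni's bound on the variation of the Hodge norm \cite{Forni}.

\section{The second variation}\label{S:variation}

We begin with the definition of $S$. Let $\Sigma$ be a finite set containing the zeros and poles of $q$, and let $\cD$ be the space of smooth vector fields $f\,\partial_z$ with compact support in $X-\Sigma$. The coefficient $f$ is only defined up to sign, but $f_z$ and $f_{\zb}$ are functions on $X$. Let $E\subset L^2$ be the closure of $\{f_{\zb}:f\in\cD\}$.

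By Weyl's Lemma, $E^\perp$ consists of the conjugates of the $L^2$ holomorphic functions on $X-\Sigma$. Thus $E^\perp$ is the image of $\Pi$, and $\mu$ is null exactly when it pairs to zero with $Q_0$. In particular, $N(\mu)=0$ if $\mu$ is null.

Integration by parts gives $\norm{f_z}=\norm{f_{\zb}}$. So $f_{\zb}\mapsto f_z$ extends to an isometry $S\colon E\to L^2$, and we set $S=0$ on $E^\perp$. Enlarging $\Sigma$ changes neither $E$ nor $S$. Another integration by parts shows that
$$c(\mu,\nu)=\int_X\mu\,S\nu$$
is symmetric. We also have, in the sense of distributions,
\begin{equation}\label{E:local}
(S\mu)_{\zb}=\mu_z\quad\text{on }X-\Sigma.
\end{equation}
So locally $S$ agrees with the planar Beurling transform $S_0$, up to adding a holomorphic function.

Now let $Y$, $X$, $q$ be as in Theorem \ref{T:variation}, and let $r=d(Y,X)$. The main estimate bounds the change in distance by an $L^2$ norm.

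\begin{lem}\label{L:L2}
There is a constant $C$ such that, for every family of Beltrami differentials on $X$ with $\norm{\nu_t}_\infty=O(t)$,
$$d(Y,X_{\nu_t})\le r+\Re\int_X\nu_t+C\norm{\nu_t}^2+o(t^2).$$
\end{lem}

The $o(t^2)$ term may depend on the family, but $C$ does not.

\begin{proof}
Let $q_Y$ be the initial differential, with area one. In flat coordinates the Teichm\"uller map is $x+iy\mapsto e^rx+ie^{-r}y$. It preserves area, and we use it to identify functions on $X$ and $Y$.

The Reich--Strebel inequality \cite[Chapter 6]{Gar} states that, if $G\colon Y\to Z$ is a quasiconformal map respecting the markings, with Beltrami differential $\sigma$, then
$$e^{2d(Y,Z)}\le\sup_{\phi}\int_Y\frac{\big|1+\sigma\phi/|\phi|\big|^2}{1-|\sigma|^2}\,|\phi|,$$
where $\phi$ ranges over the area one elements of $Q(Y)$. The fraction equals $|DG(e)|^2/\det DG$, where $e$ is a unit vector that is horizontal for $\phi$.

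Apply this to the composition $Y\to X\to X_\nu$, with $\nu=\nu_t$. Put $a=\phi/q_Y$ and
$$\Phi(a)=\left(\Re\sqrt a+ie^{-2r}\Im\sqrt a\right)^2.$$
The integral is then $e^{2r}$ times
\begin{equation}\label{E:energy}
\int\frac{|\Phi(a)|(1+|\nu|^2)+2\Re(\nu\Phi(a))}{1-|\nu|^2}.
\end{equation}
The function $\Phi$ is $2$-Lipschitz, $\Phi(1)=1$, and $|\Phi(a)|=|a|-\kappa(|a|-\Re a)$ with $\kappa=(1-e^{-4r})/2$. Since $\int|a|=1$, it follows that \eqref{E:energy} is at most
$$1+2\Re\int\nu+2\norm{\nu}^2+\cE+O(t^3),$$
where
$$\cE=-\kappa\int(|a|-\Re a)+8\int|\nu|\,|a-1|.$$
It suffices to find $C$ so that, given any sequence $t\to0$ and any choice of $a$ for each $t$, we have $\cE\le C\norm{\nu}^2+o(t^2)$ along a subsequence.

Let $s=\int|a-1|$. If $s=o(t)$ then $\cE\le o(t^2)$, so we can assume $t=O(s)$. The first integral in $\cE$ vanishes only for $a=1$. So if $s$ is bounded below, compactness gives $\cE<0$ eventually.

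We may therefore assume that $s\to0$, and that $(a-1)/s$ converges in the finite dimensional space $Q(Y)/q_Y$ to some $b\neq0$. From $\int|a|=1$ we get $\int\Re b=0$. Fatou's Lemma gives
$$\liminf\frac1{s^2}\int(|a|-\Re a)\ge\frac12\int(\Im b)^2.$$
The second term of $\cE$ is $8s\int|\nu||b|+o(s^2)$, which is $O(s^2)$. So if $\Im b\notin L^2$, then again $\cE<0$ eventually.

If $\Im b\in L^2$, then looking at the leading Laurent term at each pole shows that $b\in L^2$. The $L^2$ elements of $Q(Y)/q_Y$ with $\int\Re b=0$ form a finite dimensional real vector space, on which $\norm{\Im b}$ is a norm. Hence $\norm{b}\le C_0\norm{\Im b}$, with $C_0$ depending only on $q_Y$. Eventually
$$\cE\le-\frac\kappa4s^2\norm{\Im b}^2+8C_0\,s\norm{\Im b}\norm{\nu}\le\frac{64C_0^2}{\kappa}\norm{\nu}^2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:variation}]
Include the marked points in $\Sigma$, and fix $f\in\cD$. For small $t$, the formula $h(z)=z+tf(z)$ defines a diffeomorphism of $X$ that is isotopic to the identity relative to $\Sigma$. Let $\nu_t$ be the Beltrami differential of $h^{-1}\colon X\to X_{t\mu}$, so that $X_{\nu_t}=X_{t\mu}$ in Teichm\"uller space. With $\sigma=h_{\zb}/h_z$, we have
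$$\nu_t\circ h=\frac{t\mu-\sigma}{1-t\mu\bar\sigma}\cdot\frac{h_z}{\overline{h_z}}.$$
The Jacobian of $h$ is $|h_z|^2(1+O(t^2))$, and $\int f_{\zb}=0$. Changing variables gives
\begin{align*}
\int\nu_t&=\int\left(t\mu h_z^2-h_{\zb}h_z\right)+O(t^3)\\
&=tN(\mu)+t^2\int\left(2\mu f_z-f_{\zb}f_z\right)+O(t^3),\\
\norm{\nu_t}^2&=t^2\norm{\mu-f_{\zb}}^2+O(t^3).
\end{align*}
By Lemma \ref{L:L2}, the $\limsup$ in the theorem is at most
$$\Re\int\left(2\mu f_z-f_{\zb}f_z\right)+C\norm{\mu-f_{\zb}}^2.$$
Now let $f_{\zb}$ tend to $\mu-\Pi\mu$ in $L^2$. Then $f_z\to S\mu$, and the integral tends to $2c(\mu)-c(\mu-\Pi\mu)=c(\mu)$.
\end{proof}

For non-zero $\psi\in Q(X)$, write $\mu_\psi=\bar\psi/|\psi|$. As a function this is $\bar a/|a|$, where $a=\psi/q$. The path $t\mapsto X_{(\tanh t)\mu_\psi}$ is a unit speed geodesic.

\begin{cor}\label{C:test}
Suppose the conclusion of Theorem \ref{T:main} fails for $Y$ and $r$. Let $X$ be any point at distance $r$ from $Y$, with terminal differential $q$. Then for all $\mu=\mu_\psi$ on $X$,
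\begin{equation}\label{E:test}
\Re\left(c(\mu)\overline{N(\mu)}^2\right)\le C|N(\mu)|^2\norm{\Pi\mu}^2,
\end{equation}
and $c(\mu)=0$ if $\mu$ is null.
\end{cor}

\begin{proof}
By Theorem \ref{T:variation}, $\Re c(\mu)+C\norm{\Pi\mu}^2\ge0$ whenever $\mu=\mu_\psi$ and $\Re N(\mu)=0$. If $N(\mu)\neq0$, apply this to $i\mu\overline{N(\mu)}/|N(\mu)|$. If $\mu$ is null, apply it to every $e^{i\theta}\mu$.
\end{proof}

Null geodesic directions are supplied by the following.

\begin{lem}\label{L:BU}
If $V\subset Q(X)$ is a subspace with $\dim V>\dim Q_0$, then $\mu_\psi$ is null for some non-zero $\psi\in V$.
\end{lem}

\begin{proof}
Pairing with $\mu_\psi$ defines an odd continuous map from the unit sphere of $V$ to $Q_0^*$. It has a zero by the Borsuk--Ulam Theorem.
\end{proof}

\section{Tori and hyperelliptic surfaces}\label{S:low}

\begin{lem}\label{L:torus}
Let $X$ be a torus with $q=dz^2$, marked at two distinct points $\pm x$. There is a $\psi\in Q(X)$, invariant under $z\mapsto-z$, such that $\mu=\mu_\psi$ is null and $c(\mu)\ne0$.
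\end{lem}

\begin{proof}
Here $Q_0=\bC q$, and $Q(X)$ is two dimensional and consists of even differentials. Lemma \ref{L:BU} gives $\psi=a\,dz^2$ with $\int\mu=0$. The function $a$ is not constant, so it has simple poles at $\pm x$ and zeros at two points $\pm p$, which may coincide.

Let $f$ and $f^*$ be the odd functions on $X$ with $f_{\zb}=\mu$ and $f^*_{\zb}=\bar\mu$. They lie in $W^{1,s}$ for all $s<\infty$, and $S\mu=f_z$. If $u$ is an elliptic function with simple poles and $F\in W^{1,s}$ with $s>2$, then Stokes' Theorem gives
\begin{equation}\label{E:stokes}
\int_X uF_{\zb}=-\pi\sum_w F(w)\res_wu.
\end{equation}
Note also that $\mu_z=-\mu a'/(2a)$ and $\bar\mu_z=\bar\mu a'/(2a)$, and that these derivatives are in $L^s$ for $s<2$.

Take $u=a'/a$ and $F=f^2$. The left side of \eqref{E:stokes} is $-4\int\mu_zf=4c(\mu)$, so
\begin{equation}\label{E:torus}
c(\mu)=-\frac\pi4\sum_w\ord_w(a)f(w)^2=\frac\pi2\left(f(x)^2-f(p)^2\right).
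\end{equation}
We will show that $|f(p)|<|f(x)|$.

Take $u=a$, with $F=f$ and then $F=f^*$. Since $a\mu=|a|$, while $a\bar\mu$ has non-constant argument, we get
$$|f^*(x)|=\frac{|\int a\bar\mu|}{2\pi|\res_xa|}<\frac{\int|a|}{2\pi|\res_xa|}=|f(x)|.$$
If $p=-p$ then $f(p)=0$ and we are done. Otherwise $1/a$ has simple poles at $\pm p$, and the same argument with $u=1/a$ gives $|f(p)|<|f^*(p)|$.

Finally take $u=a'/a$ and $F=ff^*$. The left side of \eqref{E:stokes} is
$$\int\left(-2\mu_zf^*+2\bar\mu_zf\right)=2\int\left(f_{\zb}f^*_z-f^*_{\zb}f_z\right)=0.$$
Hence $f(p)f^*(p)=f(x)f^*(x)$, and
$$|f(p)|^2\le|f(p)f^*(p)|=|f(x)f^*(x)|<|f(x)|^2.\qedhere$$
\end{proof}

\begin{prop}\label{P:low}
Theorem \ref{T:main} holds if $g\le1$ or if $Y$ is hyperelliptic. In particular, it holds if $g\le2$.
\end{prop}

\begin{proof}
By Corollary \ref{C:test}, it suffices to choose the initial differential $q_Y$ so that, at distance $r$ from $Y$, there is a null $\mu_\psi$ with $c(\mu_\psi)\ne0$. If $g=1$ then $n\ge2$. We take $q_Y$ holomorphic and apply Lemma \ref{L:torus} to two of the marked points.

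For the other cases, note that pulling back by a branched cover sends $E$ into $E$, sends $E^\perp$ into $E^\perp$, and commutes with $S$. So the property of being null with $c\neq0$ passes both up and down branched covers.

If $g=0$ then $n\ge5$. Let $q_Y$ have simple poles at exactly four marked points. The double cover of $X$ branched over these is a flat torus, on which a fifth marked point has two preimages $\pm x$. The differential from Lemma \ref{L:torus} descends to a differential on $X$ with at most simple poles at these five points.

If $Y$ is hyperelliptic of genus at least two, run the genus zero construction on the quotient sphere, using five of the branch points. Both differentials pull back to holomorphic differentials, and the Teichm\"uller deformation commutes with the cover.
\end{proof}

\section{Higher genus}\label{S:high}

\subsection{A null direction with a multiple zero}
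Assume now that $g\ge3$ and that $Y$ is not hyperelliptic. All quadratic differentials in this section are holomorphic on the closed surface, and the marked points play no role. We write $K$ for a canonical divisor.

Let $q_Y$ be the square of a non-zero section of the canonical bundle twisted by a non-trivial $2$-torsion line bundle. Let $X$ be the point at distance $r$ in this direction, with terminal differential $q$. Then $q$ has zeros of even order and is not the square of an Abelian differential. By Riemann--Roch,
$$Q_0=H^0\left(2K-\tfrac12\operatorname{div}q\right)$$
has dimension $g-1$.

The hyperelliptic locus is a closed analytic set that does not contain $Y$, so it meets the Teichm\"uller disk of $q_Y$ in a discrete set. After multiplying $q_Y$ by a suitable $e^{i\theta}$, we can assume that $X$ is not hyperelliptic.

\begin{lem}\label{L:choice}
There are a point $y\in X$ with $q(y)\ne0$, and quadratic differentials $\psi_0,\phi_0,\phi_1$ on $X$, with the following properties.
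\begin{enumerate}
\item $\mu_{\psi_0}$ is null, and $\psi_0$ has a zero of order $m\ge3$ at $y$.
\item $\phi_j$ has order exactly $j$ at $y$.
\item Away from $y$, the poles of $\phi_j/\psi_0$ have order at most $m-2$, except that when $m=3$ there may be double poles at zeros of $q$.
\end{enumerate}
\end{lem}

\begin{proof}
Pick $y$ with $q(y)\neq 0$. If $g=3$, also avoid the finitely many points for which $2y+2y'\sim K$ for some $y'$. The differentials vanishing to order at least $2g-3$ at $y$ form a space of dimension at least $g$. So Lemma \ref{L:BU} gives $\psi_0$ satisfying (1), with $m\ge2g-3$. If $m=3$ and $\psi_0$ has a zero of order at least $4$ at a point where $q\ne0$, replace $y$ by that point and update $m$.

For $x\neq y$, let $e_x$ be the pole order allowed by (3), and set
$$D=(m-2)y+\sum_{x\ne y}\min(\ord_x\psi_0,e_x)\,x.$$
It suffices to show that $H^0(K-D)=0$. Indeed, Riemann--Roch then gives functions $h_j\in H^0(D+2y)$ with a pole of order exactly $m-j$ at $y$, and we take $\phi_j=h_j\psi_0$.

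Suppose $m\ge4$. Then $m\ge g+1$, and
$$\deg D\ge\min(4g-6,\,2m-4)\ge2g-2.$$
So $H^0(K-D)\neq0$ forces $D\sim K$ and $m=g+1$, and forces $\psi_0$ to have exactly one other zero $y'$. Since $m\geq 2g-3$, we have $g=3$ or $g=4$. If $g=3$, then $\operatorname{div}\psi_0=4y+4y'$, so $y$ was not replaced, and $2y+2y'\sim K$ contradicts its choice. If $g=4$, then $3y+3y'\sim K$ and $5y+7y'\sim2K$. This gives $y\sim y'$, which is impossible.

Suppose $m=3$. Then $X$ is a plane quartic, $\psi_0$ is cut out by a conic, and all zeros of $\psi_0$ of order greater than $3$ are zeros of $q$. It follows that $\deg D\ge3$. If a line $\ell$ contains $D$, then it meets the conic with multiplicity at least $3$, so the conic is a union $\ell\cup\ell'$. We have $\ell'\ne\ell$ because $m$ is odd.

Every zero of $\psi_0$ appears in $D$ and so lies on $\ell$. Hence $\ell'$ meets $X$ only at the point $x=\ell\cap\ell'$, with multiplicity $4$. Then $\ord_x\psi_0\ge5$, so $q(x)=0$ and $D\ge2x$. Both lines are now tangent to $X$ at $x$, which is a contradiction.
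\end{proof}

Let $z$ be a flat coordinate centered at $y$. After scaling by constants we can assume that
$$\psi_0=z^m(1+O(z))\,dz^2,\qquad\phi_j=z^j(1+O(z))\,dz^2.$$
Given $A,B\in\bC$ and $\rho\geq 0$, define
$$\psi_\rho=\psi_0+\rho^{m-1}A\phi_1+\rho^mB\phi_0,\qquad\mu_\rho=\mu_{\psi_\rho}.$$
At scale $\rho$ around $y$, the differential $\psi_\rho$ looks like the polynomial
$$P(z)=z^m+Az+B.$$

\subsection{The planar model}
On $\bC$, set
$$\mu_P=\frac{\bar P}{|P|},\qquad\mu_\infty=\left(\frac{\zb}{|z|}\right)^m,\qquad\delta_P=\mu_P-\mu_\infty.$$
Then $\delta_P$ is bounded and is $O(|z|^{1-m})$. Define
$$f_\infty=\frac{2}{m+2}\,\zb\mu_\infty,\qquad u=\frac1{\pi z}*\delta_P,\qquad f=f_\infty+u.$$
Thus $(f_\infty)_{\zb}=\mu_\infty$, $f_{\zb}=\mu_P$, and $u_z=S_0\delta_P\in L^2$. The planar versions of $N$ and $c$ are
$$N(P)=\int_\bC\delta_P,\qquad c(P)=\int_\bC\delta_P\left(2(f_\infty)_z+u_z\right).$$
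Both are understood as limits of integrals over $|z|<M$ as $M\to\infty$.

Call a homogeneous function on $\bC-\{0\}$ \emph{negative} if its restriction to the unit circle is a combination of the $e^{-ik\theta}$ with $k\ge1$. Negative functions have mean zero on circles about the origin, and their products are negative. The functions $\mu_\infty$, $f_\infty$ and $(f_\infty)_z$ are negative. At infinity we have
\begin{equation}\label{E:infinity}
\delta_P=\delta^\flat+O(|z|^{-3}),\qquad u=u^\flat+o(|z|^{-1}),
\end{equation}
where $\delta^\flat$ and $u^\flat$ are negative, of degrees $-2$ and $-1$.

To see this, take $\delta^\flat=0$ if $m\ge4$, and $\delta^\flat=\frac12\mu_\infty(\bar A\zb^{-2}-Az^{-2})$ if $m=3$. In the second case $\delta^\flat$ is the $\zb$-derivative of a negative function of degree $-1$. After subtracting a cut-off of that function from $u$, what remains is the Cauchy transform of a bounded $O(|z|^{-3})$ function. This is a multiple of $1/z$ up to $o(|z|^{-1})$.

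It follows that the limits defining $N(P)$ and $c(P)$ exist, and that $N(P)$ is continuous in $(A,B)$. A change of variables shows that replacing $P(z)$ by $e^{im\theta}P(e^{-i\theta}z)$ has the effect
\begin{equation}\label{E:rotate}
N(P)\mapsto e^{-im\theta}N(P),\qquad c(P)\mapsto e^{-i(2m+2)\theta}c(P).
\end{equation}

When $P$ has distinct roots, the forms $z^jdz/w$ with $0\le j\le m-2$ are a basis for the first cohomology of the affine curve $w^2=P(z)$. So there is a unique polynomial $R$ of degree at most $m-2$ such that the periods of $R\,dz/w$ are the complex conjugates of those of $w\,dz$.

\begin{lem}\label{L:residue}
If $P$ has distinct roots, then
\begin{equation}\label{E:plane}
c(P)=-\frac\pi4\sum_{P(p)=0}f(p)^2=-\pi\sum_{P(p)=0}\left(\frac{R(p)}{P'(p)}\right)^2.
\end{equation}
\end{lem}

\begin{proof}
The integrand defining $c(P)$ equals
$$\mu_Pf_z-\mu_\infty(f_\infty)_z+\left(u_{\zb}(f_\infty)_z-u_z(f_\infty)_{\zb}\right).$$
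The second term is negative and the third is a Jacobian. The first is
$$\mu_Pf_z=(\mu_Pf)_z+\frac{P'}{4P}(f^2)_{\zb}.$$
By Stokes' Theorem, the integral over $|z|<M$ is $-\frac\pi4\sum f(p)^2$ plus constant multiples of the means over $|z|=M$ of
$$\zb\mu_Pf,\qquad\frac{zP'}{P}f^2,\qquad u\,\partial_\theta f_\infty.$$
By \eqref{E:infinity}, each of these is a sum of negative functions plus $o(1)$. This proves the first equality.

Next, $(fw)_{\zb}=\bar w$. So $\overline{w\,dz}-d(fw)$ is a closed $(1,0)$ form, and it equals $R_1\,dz/w$ with
$$R_1=-Pf_z-\tfrac12P'f.$$
The function $R_1$ is holomorphic away from the roots and locally $L^2$, so it is entire. Since $f_z$ is locally $L^2$, we have $R_1(p)=-\frac12P'(p)f(p)$ at each root.

In a sector near infinity, $fw-\overline{\int w\,dz}$ is holomorphic. Its leading terms cancel, and it is $O(|z|^{m/2-1})$. Cauchy's estimate gives $R_1=O(|z|^{m-2})$. Hence $R_1=R$, and the second equality follows.
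\end{proof}

\begin{lem}\label{L:model}
The planar model has the following properties.
\begin{enumerate}
\item If $A=0$ and $|B|=1$, then $c(P)=0$ and $N(P)=N_0\bar B$, with $N_0>0$.
\item If $m=3$ and $|B|=1$, then $c(P)=c_0\bar A\bar B^2+O(|A|^2)$, with $c_0\ne0$.
\item $c(P)$ does not vanish on any non-empty open set of pairs $(A,B)$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{E:rotate}, in (1) and (2) we can assume $B=1$.

(1) Taking $\theta=2\pi/m$ in \eqref{E:rotate} gives $c(P)=0$, since $m\ge3$. The mean of $\delta_P$ over $|z|=M$ is the derivative at $x=1$ of the mean of $|x+z^m|$. The latter is an even, strictly convex function of the real variable $x$, so the derivative is positive.

(2) By \eqref{E:plane}, $c(P)$ is real analytic near $A=0$. By \eqref{E:rotate} with $\theta=2\pi/3$, its linear term is a multiple of $\bar A$. The roots and the periods of $z^jdz/w$ depend holomorphically on $A$, so
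$$c_0=-2\pi\sum_{p^3=-1}\frac{R(p)\dot R(p)}{P'(p)^2},$$
where the periods of $\dot R\,dz/w$ are conjugate to those of $z\,dz/(2w)$.

On $w^2=z^3+1$, the classes of $dz/w$ and $z\,dz/w$ span the two eigenlines of $z\mapsto e^{2\pi i/3}z$, and these lines are complex conjugate. Also $w\,dz$ is cohomologous to $\frac35dz/w$. So $R$ is a non-zero multiple of $z$, and $\dot R$ is a non-zero constant. Since $\sum p/P'(p)^2=-\frac13$, we get $c_0\neq0$.

(3) We first recall why the determinant of the period matrix of the basis $z^jdz/w$ is a non-zero constant; compare \cite[Chapter 12]{AGV}. Its square is a single valued holomorphic function on the space of monic degree $m$ polynomials with distinct roots. The periods grow at most logarithmically when two roots collide, so this function extends to all monic polynomials. It is invariant under $P(z)\mapsto t^{-m}P(tz)$, because $\sum_{j=0}^{m-2}(j+1-m/2)=0$. Hence it is constant.

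Let $\Omega$ be the universal cover of the connected set of pairs $(A,B)$ for which $P$ has distinct roots. For $P,\tilde P\in\Omega$, let $R$ be the polynomial of degree at most $m-2$ such that the periods of $R\,dz/\sqrt P$ are conjugate to the corresponding periods of $\sqrt{\tilde P}\,dz$. Set
$$G(P,\tilde P)=\sum_{P(p)=0}\left(\frac{R(p)}{P'(p)}\right)^2.$$
This is holomorphic in $P$ and anti-holomorphic in $\tilde P$, and $c(P)=-\pi G(P,P)$. If $c$ vanished on an open set, then $G$ would vanish identically.

Consider $P_\e=z^m-mz+m-1+\e$ for small $\e>0$. The polynomial $P_0$ has a double root at $1$, and its other roots are simple. Let $\beta$ be a fixed small circle around $1$. The period of $\sqrt{P_\e}\,dz$ over $\beta$ is asymptotic to a non-zero multiple of $\e$. Fix $\tilde P=P_{\e_0}$ with $\e_0$ small, so that this period is non-zero, and let $P=P_\e$ with $\e\to0$.

By Cramer's rule, the coefficients of $R$ are $O(|\log\e|^m)$. The period of $R\,dz/\sqrt{P_\e}$ over $\beta$ is a fixed non-zero number. It is also a fixed non-zero multiple of $R(1)$, up to $O(\e|\log\e|^m)$. So $R(1)$ has a non-zero limit.

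At each of the two roots $p=1+O(\sqrt\e)$, the value $R(p)$ has this same limit, and $P_\e'(p)^2\sim-2m(m-1)\e$. These two roots contribute a term of order $1/\e$ to $G$, while the others contribute $O(|\log\e|^{2m})$. So $G$ is not identically zero.
\end{proof}

\subsection{Splitting the zero}
We now compare $\mu_\rho$ with the planar model.

\begin{prop}\label{P:blowup}
There are a constant $\lambda\in\bC$ and real linear maps $\ell_1,\ell_2\colon\bC\to\bC$, which vanish if $m\ge4$, such that for each fixed $(A,B)$, as $\rho\to0$,
\begin{align*}
N(\mu_\rho)&=\rho^2\big(N(P)+\ell_1(A)\big)+o(\rho^2),\\
c(\mu_\rho)-c(\mu_0)&=\rho^2\big(c(P)+2\lambda N(P)+\ell_2(A)\big)+o(\rho^2),\\
\norm{\Pi\mu_\rho}^2&=o(\rho^2).
\end{align*}
\end{prop}

\begin{proof}
Put $\delta=\mu_\rho-\mu_0$, so that $|\delta|\le2\min(1,|\psi_\rho/\psi_0-1|)$. Let $U$ be a small flat disk centered at $y$. On $U$,
\begin{equation}\label{E:inner}
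|\delta|=O\left(\min\left(1,(\rho/|z|)^{m-1}\right)\right),
\end{equation}
and $\delta(\rho z)\to\delta_P(z)$ almost everywhere. Write $|q|=\alpha^2dA$, where $dA$ is a smooth area form. In this proof, $L^s$ with $s\ne2$ refers to $dA$.

\smallskip
\emph{Step 1: $\delta$ outside $U$.} Suppose $m\ge4$. Choose $\tau\le1$ with $\tau(m-1)>2$ and $\tau(m-2)<2$. By Lemma \ref{L:choice}(3), in a local coordinate $\zeta$ at any point outside $U$ we have $|\delta|=O((\rho^{m-1}|\zeta|^{2-m})^\tau)$. So $\alpha\delta=o(\rho^2)$ in $L^s(X-U)$ for some $s>1$.

Suppose $m=3$. Since $\alpha=O(|\zeta|)$ at the zeros of $q$, the same lemma gives $\alpha\delta=O(\rho^2/|\zeta|)$. By dominated convergence, $\rho^{-2}\alpha\delta\to\alpha\dot\delta$ in $L^{3/2}(X-U)$, where
$$\dot\delta=\frac{\mu_0}2\left(\overline{A\phi_1/\psi_0}-A\phi_1/\psi_0\right).$$

In both cases $\int_{X-U}|\delta|^2=o(\rho^2)$. Together with \eqref{E:inner}, we also get $\int\alpha|\delta|\,dA=O(\rho^2|\log\rho|)$. This bounds the pairing of $\delta$ with each element of $Q_0$. Since $\Pi\mu_\rho=\Pi\delta$, the third estimate of the proposition follows.

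\smallskip
\emph{Step 2: the function $S\mu_0$.} Near any point write $q=\omega(\zeta)^2d\zeta^2$, which is possible because the zeros of $q$ have even order. By \eqref{E:local}, $\omega S\mu_0$ differs from the planar Beurling transform of a cut-off of $\bar\omega\mu_0$ by a function that is holomorphic on a punctured disk. That function is $L^2$, so it extends over the puncture. Hence $\alpha S\mu_0\in L^s$ for all $s<\infty$.

Near $y$, the difference $\mu_0-\mu_\infty$ is Lipschitz. So \eqref{E:local} shows that $S\mu_0-(f_\infty)_z$ has bounded $\zb$-derivative, and is therefore H\"older continuous of every exponent less than one. This defines $\lambda$ by
$$S\mu_0=(f_\infty)_z+\lambda+O(|z|^{1/2}).$$

\smallskip
\emph{Step 3: the terms linear in $\delta$.} Let $(W,W_\infty)$ be either $(1,1)$ or $(S\mu_0,(f_\infty)_z+\lambda)$. We claim that
\begin{equation}\label{E:linear}
\rho^{-2}\int_X\delta W\to\int_\bC\delta_PW_\infty+\ell(A),
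\end{equation}
where $\ell$ is real linear, and is zero if $m\ge4$. For $m\ge4$, the part outside $U$ tends to zero by Steps 1 and 2 and H\"older's inequality. The part inside $U$ converges by \eqref{E:inner} and dominated convergence.

Let $m=3$. Near $y$, the product $\dot\delta W$ is a sum of negative functions of degree $-2$ plus $O(|z|^{-3/2})$. So the principal value $\ell(A)=\int_X\dot\delta W$ exists. Fix a large $M$. The disk $|z|<M\rho$ contributes $\int_{|z|<M}\delta_PW_\infty+o(1)$ to the left side of \eqref{E:linear}. On the rest of $U$ we have $\delta=\rho^2\dot\delta+O(\rho^3|z|^{-3})$. So the complement of that disk in $X$ contributes $\ell(A)+O(1/M)+o(1)$. Letting $\rho\to0$ and then $M\to\infty$ proves the claim.

\smallskip
\emph{Step 4: the quadratic term.} Let $\delta_U$ be $\delta$ on $U$ and zero elsewhere. We have $\norm{\delta_U}=O(\rho)$ and $\norm{\delta-\delta_U}=o(\rho)$, so $c(\delta)=c(\delta_U)+o(\rho^2)$.

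On a slightly larger flat disk, $S\delta_U-S_0\delta_U$ is holomorphic with $L^2$ norm $O(\rho)$. It is therefore $O(\rho)$ on $U$, and its integral against $\delta_U$ is $o(\rho^2)$. Since $\delta_U(\rho z)\to\delta_P$ in $L^2(\bC)$, we conclude that
$$c(\delta)=\rho^2\int_\bC\delta_P\,S_0\delta_P+o(\rho^2).$$
The first two estimates now follow from \eqref{E:linear}, because $N(\mu_\rho)=\int\delta$ and
$$c(\mu_\rho)-c(\mu_0)=2\int_X\delta\,S\mu_0+c(\delta).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Suppose the conclusion fails for $Y$ and $r$. By Proposition \ref{P:low}, we are in the setting of this section. Corollary \ref{C:test} gives $c(\mu_0)=0$. Apply \eqref{E:test} to $\mu_\rho$, divide by $\rho^6$, and let $\rho\to0$. By Proposition \ref{P:blowup}, for all $A$ and $B$,
\begin{equation}\label{E:limit}
\Re\left(\big(c(P)+2\lambda N(P)+\ell_2(A)\big)\,\overline{\big(N(P)+\ell_1(A)\big)}^{\,2}\right)\le0.
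\end{equation}
For $A=0$ and $|B|=1$, Lemma \ref{L:model}(1) turns this into $\Re(\lambda B)\le0$. Hence $\lambda=0$.

If $m\ge4$, then \eqref{E:limit} now says that $c(P)\overline{N(P)}^2$ has non-positive real part. The rotation in \eqref{E:rotate} multiplies this quantity by $e^{-2i\theta}$, so it must vanish identically. Since $N(P)\ne0$ for $P$ near $z^m+1$, this contradicts Lemma \ref{L:model}(3).

If $m=3$, take $|B|=1$ and replace $A$ by $tA$ in \eqref{E:limit}. Divide by $t$ and let $t\to0^+$. By Lemma \ref{L:model}(1) and (2),
$$\Re\left(c_0\bar A+\ell_2(A)B^2\right)\le0.$$
Averaging over $B$ gives $\Re(c_0\bar A)\le0$ for every $A$, which contradicts $c_0\ne0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:main}]
Let $\gamma$ be the geodesic given by Theorem \ref{T:main}, and fix a small $t>0$. The points $\gamma(\pm t)$ lie in the open ball of radius $r$ about $Y$, and their midpoint $\gamma(0)$ does not. So the open ball is not convex.

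For the closed ball, pick $X'$ close to $\gamma(0)$ with $d(Y,X')>r$. Extend the segment from $\gamma(-t)$ to $X'$ until it has length $2t$. By Teichm\"uller's Theorem, the new endpoint depends continuously on $X'$. It is therefore close to $\gamma(t)$ and lies in the ball, while $X'$ does not.
\end{proof}

\end{document}
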